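\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{thm}{Theorem}
\renewcommand{\thethm}{\Alph{thm}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cH}{\mathcal H}
\newcommand{\cD}{\mathcal D}
\newcommand{\cS}{\mathcal S}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fg}{\mathfrak g}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Fl}{Fl}
\DeclareMathOperator{\Hk}{Hk}
\DeclareMathOperator{\Res}{Res}

\begin{document}
\title{The whole Yangian from a cohomological Hall algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
To any quiver with potential we attach a cohomological Hall algebra (CoHA), the Hall double, which contains both a positive and a negative half. We determine all relations between the halves, and we show that the Hall double acts on the critical cohomology of noncommutative Hilbert schemes. For a tripled quiver, an explicit reduction of the Hall double is the whole Yangian, and other reductions are the antidominantly shifted Yangians. This is a cohomological analogue of Bridgeland's realization of quantum groups.
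\end{abstract}
\maketitle

\section{Introduction}
In this paper we obtain the whole Yangian of a quiver, including its Cartan part, from the multiplication in a single cohomological Hall algebra. For quantum groups and Hall algebras over finite fields, the corresponding step was taken by Bridgeland \cite{Br}.

The CoHA of a quiver with potential \cite{KS} plays the role of a positive half, and Soibelman \cite[\S 1.1]{So} raised the problem of constructing the full algebra. Yang and Zhao \cite{YZ2} did so for the spherical part of the preprojective CoHA. They adjoin a Cartan subalgebra, construct a coproduct and a residue pairing, and form a reduced Drinfeld double. In that approach the commutation relations between the halves are supplied by the pairing. In ours they come from the geometry of one moduli stack.

Let $(\Gamma,W)$ be a quiver with potential, with a torus $T$ scaling the arrows. Take $\Gamma$ together with its opposite quiver, on which $T$ acts by the inverse weights. Join the two copies $i^+,i^-$ of each vertex by arrows
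\[ a_i:i^+\to i^-,\qquad b_i:i^-\to i^+ \]
which have weight zero and do not occur in the potential. The \emph{Hall double} $\cD$ is the CoHA of this quiver, supported on representations whose composition factors are killed by all $a_i,b_i$. The precise definition is in \S\ref{sec:double}. It contains the CoHAs $\cH^+$ and $\cH^-$ of the two halves.

In dimension $(1,1)$ at one vertex, the support is the cross $\{ab=0\}$. The two products of rank one classes are, up to sign, the classes of the two axes. Their commutator is a nonzero class killed by the difference $z-w$ of the Chern roots. These torsion classes will be the Cartan generators.

For dimension vectors $n,n'$, let $z_{i,s}$ and $w_{i,t}$ be the Chern roots on the two halves, and write their resultant as
\begin{equation}\label{eq:res}
\rho_{n,n'}=\prod_{i}\prod_{s\le n_i,\ t\le n'_i}(z_{i,s}-w_{i,t})=\sum\rho'\otimes\rho''.
\end{equation}
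Let $K$ be the fraction field of $H^*_T(\mathrm{pt})$. In \S\ref{sec:bar} and \S\ref{sec:pres} we prove the following.

\begin{thm}\label{A}
For every quiver with potential, the algebra $\cD\otimes K$ is the free product of $\cH^+\otimes K$ and $\cH^-\otimes K$ modulo the supercommutation relations
\begin{equation}\label{eq:loc}
\sum[\rho'\alpha,\rho''\beta]=0,\qquad \alpha\in\cH^+_n,\ \beta\in\cH^-_{n'}.
\end{equation}
\end{thm}

The theorem describes the entire CoHA $\cD\otimes K$. It assumes neither symmetry of the quiver, nor purity, nor spherical generation. In \S\ref{sec:action} we show, in the same generality, that Hecke operators satisfy \eqref{eq:loc}.

\begin{thm}\label{B}
For every quiver with potential, the raising and lowering operators of the nilpotent CoHA on the critical cohomology of noncommutative Hilbert schemes extend to an action of $\cD\otimes K$.
\end{thm}

In \S\ref{sec:Yangian} we take $\Gamma$ to be the triple of a quiver $Q$. Let $(c_{ij})$ be the Cartan matrix of $Q$, and let $n_{ij}$ be the number of arrows from $i$ to $j$ in the triple. The algebra $\cD$ has rank one classes $e_{i,r},f_{i,r}$, and we put $\xi_{i,r}=[e_{i,r},f_{i,0}]$. By the Yangian of $Q$ we mean the algebra in Drinfeld's presentation whose halves are the preprojective CoHA and its opposite (Definition~\ref{def:Y}). The equivariant parameters are inverted only if $Q$ has edge-loops.

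\begin{thm}\label{C}
\begin{enumerate}
\item Suppose $Q$ has no edge-loops and no multiple edges. Then the Yangian of $Q$ is the quotient of $\cD$ by the relations
\[ [\xi_{i,0},e_{j,s}]=c_{ij}e_{j,s},\qquad [\xi_{i,0},f_{j,s}]=-c_{ij}f_{j,s}. \]
For $Q$ of finite type this gives Drinfeld's Yangian $Y_\hbar(\fg_Q)$ over $\C[\hbar]$.
\item Let $Q$ be arbitrary, and let $m_i\ge\max_j n_{ij}$. Then the Yangian of $Q$ shifted by $-m$ is the quotient of $\cD$ by the relations
\[ \xi_{i,0}=\dots=\xi_{i,m_i-2}=0,\qquad \xi_{i,m_i-1}=1. \]
\end{enumerate}
\end{thm}

Theorem~\ref{thm:main} treats every quiver and every antidominant shift, including zero. In finite type, part (2) allows the single relation $\xi_{i,0}=1$ at each vertex. This is the counterpart of setting acyclic classes equal to $1$ in \cite{Br}. Our reduction is not by central elements, and some reduction is unavoidable (Remark~\ref{rmk:nogo}).

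Doubles of CoHAs have been constructed in several other ways. Spherical doubles for quivers with potential appear in \cite{RSYZ}, and shifted doubles of the loop-nilpotent CoHA in \cite{JN}; both are defined through shuffle algebras. Stable envelopes give algebras of operators on framed moduli spaces \cite{COZZ}, and for quiver varieties their positive halves are identified with CoHAs in \cite{BD,SV2}. None of these constructions is a Hall algebra containing both halves. An algebraically defined common cover of the shifted Yangians of finite type appears in \cite{FKPRW}. Relations like \eqref{eq:loc} are locality relations, and the link between locality and CoHAs with zero potential is due to Dotsenko and Mozgovoy \cite{DoM}. Our proofs use Quillen's argument on posets \cite{Qu}, weight complexes in the sense of Bondarko \cite{Bo}, the approximation of stacks by framed moduli spaces from \cite{DM}, and Nakajima's comparison of the two compositions of Hecke correspondences \cite{Na}.

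We work throughout with ordinary cohomology with complex coefficients. The other oriented theories considered in \cite{YZ2} are not treated.

\section{The Hall double}\label{sec:double}
In this section we fix conventions for CoHAs with supports and define $\cD$.

\subsection{Critical cohomology}
For a function $f$, put $\varphi_fF=(R\Gamma_{\{\mathrm{Re}f\le0\}}F)|_{f^{-1}(0)}$. This functor commutes with proper direct image and smooth pullback. For $X$ smooth and $\iota:S\hookrightarrow f^{-1}(0)$ closed, put
\[ H_S(X,f)=H^*(S,\iota^!\varphi_f\C). \]
These groups have pullbacks, and pushforwards along maps which are proper on the support. They have external products, given by the Thom--Sebastiani isomorphism \cite{Ma}. Pushforwards have even degree, and all signs follow the Koszul rule.

\subsection{The CoHA with supports}\label{ss:coha}
Let $\Gamma$ be a finite quiver with vertex set $I$ and Euler form $\chi$. Let a torus $T$, possibly trivial, scale each arrow $h$ with weight $t_h$. Put $R=H_T^*(\mathrm{pt})$ and $K=\mathrm{Frac}\,R$. Let $W$ be a $T$-invariant linear combination of cycles of positive length. We also write $W$ for its trace function. For $d\in\N^I$, put
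\[ G_d=\prod_i\mathrm{GL}_{d_i},\qquad \fM_d=[\Rep_d/(G_d\times T)],\qquad M_d=\Rep_d/\!\!/G_d . \]

A \emph{support condition} is a $T$-stable Serre subcategory $\cS$ of representations, on which $W$ vanishes, and whose objects of dimension $d$ form the preimage of a closed subset $S_d\subset M_d$. The nilpotent representations are an example. Put
\[ \cH(\Gamma,W,\cS)=\bigoplus_d\cH_d,\qquad \cH_d=H_{\cS}(\fM_d,W). \]
Each $\cH_d$ is a module over the tautological ring $H^*_{G_d\times T}(\mathrm{pt})$.

Let $\Fl_{d_1,\dots,d_k}$ be the stack of representations with an increasing filtration whose successive quotients have dimensions $d_1,\dots,d_k$. It is smooth, it is projective over $\fM_{\sum d_j}$, and it is an iterated vector bundle stack over the product of the $\fM_{d_j}$ over $BT$. External product and pullback give
\begin{equation}\label{eq:kun}
\cH_{d_1}\otimes_R\dots\otimes_R\cH_{d_k}\longrightarrow H_\cS(\Fl_{d_1,\dots,d_k},W).
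\end{equation}
The Hall product is \eqref{eq:kun} for $k=2$, followed by pushforward \cite{KS,Da}. More generally, the pushforward which forgets one step of a filtration corresponds to multiplying two adjacent factors.

By the K\"unneth spectral sequence, \eqref{eq:kun} is an isomorphism after tensoring with $K$. Call $\cH$ \emph{even} if its version for trivial $T$ is concentrated in even degrees. In that case the Leray spectral sequences over $BT$ degenerate. Hence $\cH$ is free over $R$, it specializes to subtori, and \eqref{eq:kun} is an isomorphism over $R$.

\subsection{Definition of the double}\label{ss:def}
Write $(\Gamma^+,W^+,\cS^+)=(\Gamma,W,\cS)$. Let $\Gamma^-$ be the opposite quiver, in which the reverse of $h$ has weight $-t_h$. Let $W^-$ be $-W$ read backwards, and let $\cS^-$ consist of the duals of the objects of $\cS$.

Let $\Gamma^\natural$ be $\Gamma^+\sqcup\Gamma^-$ with additional arrows $a_i:i^+\to i^-$ and $b_i:i^-\to i^+$ of weight zero. Let $\cS^\natural$ be the Serre subcategory generated by $\cS^+$ and $\cS^-$. Dimension vectors of $\Gamma^\natural$ are pairs $d=(d^+,d^-)$.

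\begin{definition}
The Hall double $\cD$ is $\cH(\Gamma^\natural,W^++W^-,\cS^\natural)$, with the product on $\cD_{d_1}\otimes\cD_{d_2}$ multiplied by the sign
\[ (-1)^{d_1^-\cdot d_2^++\chi(d_2^-,d_1^-)}. \]
Its subalgebras in degrees $(n,0)$ and $(0,n)$ are denoted by $\cH^+$ and $\cH^-$.
\end{definition}

\begin{lemma}\label{lem:op}
There is an anti-isomorphism of superalgebras $\theta:\cH^-\to\cH(\Gamma,-W,\cS)$ which is linear over the tautological rings.
\end{lemma}
\begin{proof}
Transposition identifies the representation spaces of $\Gamma^-$ and $\Gamma$, and reverses filtrations. It is equivariant for the automorphism $(g,t)\mapsto((g^{\top})^{-1},t^{-1})$, which acts on tautological classes of degree $2k$ by $(-1)^k$. Compose it with multiplication by $(\sqrt{-1})^{\deg}$. The resulting map is linear over the tautological rings. The untwisted product for $\Gamma^-$ has degree $-2\chi(d_2^-,d_1^-)$, so the rescaling introduces the sign $(-1)^{\chi(d_2^-,d_1^-)}$. The twist cancels it.
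\end{proof}

\section{The bar complex}\label{sec:bar}
In this section we show that adding nilpotent arrows which do not occur in the potential does not change the bar homology of a CoHA.

\subsection{Statement}
For $\cH=\cH(\Gamma,W,\cS)$, $d\ne0$ and $k\ge1$, put
\[ B_k(\cH)_d=\bigoplus_{d_1+\dots+d_k=d,\ d_j\neq0}H_\cS(\Fl_{d_1,\dots,d_k},W). \]
Let $\partial$ be the alternating sum of the pushforwards which forget one step. When \eqref{eq:kun} is an isomorphism, this is the reduced bar complex of the algebra $\cH$.

Let $\Gamma^\circ\subset\Gamma$ be a subquiver with the same vertices. Let $W$ be a potential and $\cS^\circ$ a support condition for $\Gamma^\circ$. Regard representations of $\Gamma^\circ$ as representations of $\Gamma$ on which the new arrows vanish, and let $\cS$ be the Serre subcategory generated by $\cS^\circ$. The flag stacks of $\Gamma^\circ$ are closed substacks of those of $\Gamma$.

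\begin{theorem}\label{thm:bar}
Pushforward along these closed embeddings is a quasi-isomorphism
\[ j_*:B_\bullet\bigl(\cH(\Gamma^\circ,W,\cS^\circ)\bigr)\longrightarrow B_\bullet\bigl(\cH(\Gamma,W,\cS)\bigr). \]
\end{theorem}

The proof produces a homotopy equivalence at the level of sheaves, with no potential, and then applies vanishing cycles. It uses three lemmas.

\subsection{Three lemmas}
For a representation $V$, the chains $0\ne N_0\subsetneq\dots\subsetneq N_q\ne V$ of subrepresentations form a semisimplicial projective variety. Let $\Delta(V)$ be its geometric realization.

\begin{lemma}\label{lem:building}
If $V$ is not semisimple, then $\Delta(V)$ has the cohomology of a point.
\end{lemma}
\begin{proof}
The socle $\Sigma$ of $V$ is a proper subrepresentation, and it meets every nonzero subrepresentation nontrivially. Let $Z_{p,q}$ be the projective variety of chains
\[ 0\neq L_0\subsetneq\dots\subsetneq L_p\subseteq N_0\subsetneq\dots\subsetneq N_q\neq V,\qquad L_p\subseteq\Sigma. \]
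These form a bi-semisimplicial space $Z$.

Fix $q$, realize in the direction $p$, and project to the variety of chains $N_\bullet$. The fibre is the realization of the chains of nonzero subrepresentations of $N_0\cap\Sigma$. This is a cone with apex $N_0\cap\Sigma$. By proper base change, the projection is an isomorphism on cohomology for each $q$. Hence $H^*(|Z|)=H^*(\Delta(V))$.

Now fix $p$, realize in the direction $q$, and project to the chains $L_\bullet$. The fibre is a cone with apex $L_p$, because $L_p\ne V$. So $|Z|$ has the cohomology of the realization of the chains of nonzero subrepresentations of $\Sigma$. That space is a cone with apex $\Sigma$.
\end{proof}

We use mixed Hodge modules \cite{Sa}, with the $\infty$-categorical enhancement of the six operations from \cite{Tu}. Recall that $\Hom(E,E')=0$ if $E$ has weights $\le0$ and $E'$ has weights $\ge1$.

\begin{lemma}\label{lem:weight}
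Let $(P_J)$ be a cubical diagram in $D^b\mathrm{MHM}(Y)$, indexed by the subsets of a finite set, with maps $P_J\to P_{J'}$ for $J'\subset J$. Suppose that all $P_J$ are pure of weight zero and that the total cofibre vanishes. Then the associated complex, with terms $E_k=\bigoplus_{|J|=k}P_J$, is contractible.
\end{lemma}
\begin{proof}
The total cofibre has a finite filtration $0=F_{-1}\to F_0\to\dots\to F_N=0$ with cofibres $E_k[k]$. Put $L_k=F_k[-k]$. There are triangles
\[ L_k\to E_k\to L_{k-1}\to L_k[1], \]
and the differential is the composite $E_k\to L_{k-1}\to E_{k-1}$.

The object $L_k$ is an iterated extension of the $E_l[l-k]$ with $l\le k$, so it has weights $\le0$. Since $F_N=0$, it is also an iterated extension of the $E_l[l-k-1]$ with $l>k$, so it has weights $\ge0$. Therefore all the triangles split, and the complex is contractible.
\end{proof}

Let $\pi:M\to M^\circ$ be an affine morphism of varieties. Suppose that $\Gm$ acts along its fibres and contracts $M$ to a section $i:M^\circ\to M$. Let $f$ be a function on $M^\circ$, and write $\varphi$ for both $\varphi_f$ and $\varphi_{f\pi}$. The next lemma is well known; see \cite{Bra,Ri}.

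\begin{lemma}\label{lem:contr}
Let $F$ be a $\Gm$-equivariant constructible complex on $M$. Then $i^!F\cong\pi_!F$ and $i^!\varphi F\cong\varphi\, i^!F$, naturally in $F$. If $F$ underlies a pure complex of weight zero, so does $i^!F$.
\end{lemma}
\begin{proof}
The first isomorphism is the contraction lemma \cite{Bra}. It gives purity, since $i^!$ does not lower weights and $\pi_!$ does not raise them.

The complex $\varphi F$ is also equivariant, so it remains to commute $\varphi$ with $\pi_!$. The weighted projective stack
\[ \overline M=\bigl[(M\times\mathbb A^1\smallsetminus M^\circ\times0)/\Gm\bigr] \]
is proper over $M^\circ$, and there is an open embedding $k:M\to\overline M$. On the displayed atlas, $k_!F$ is the external product of $F$ with the extension by zero of the constant sheaf on $\mathbb A^1\smallsetminus0$. The function does not depend on the factor $\mathbb A^1$. Hence $\varphi k_!F=k_!\varphi F$. Finally, $\varphi$ commutes with direct image along $\overline M\to M^\circ$.
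\end{proof}

\subsection{Proof of Theorem~\ref{thm:bar}}
Fix $d$ and a large integer $N$. Consider representations $V$ of $\Gamma$ with maps $\C^N\to V_i$, $i\in I$, whose images generate $V$. Their moduli space is smooth, and projective over $M_d$. Apply the operation $Y\mapsto Y\times^T(\C^N\smallsetminus0)^{\operatorname{rk}T}$ to this morphism, and call the result $p:X\to M$. Define $X^\circ\to M^\circ$ in the same way for $\Gamma^\circ$, and let $S\subset M^\circ$ be the closed subset given by $\cS^\circ$.

Scaling the new arrows is an action of $\Gm$ on $X$ and $M$. It contracts $M$ to the closed subvariety $i:M^\circ\to M$, and the function $W$ is pulled back from $M^\circ$.

For $J\subset\{1,\dots,|d|-1\}$, let $X_J$ be the variety of points of $X$ with a chain of subrepresentations whose total dimensions are the elements of $J$. It is smooth, and projective over $X$. Put
\[ Z=X\times_MM^\circ,\qquad Z_J=X_J\times_XZ,\qquad X_J^\circ=X_J\times_XX^\circ. \]
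Write $p$ for all the projections to $M$ or $M^\circ$, and $\omega$ for dualizing complexes. Proper pushforward gives a morphism of cubical diagrams on $M^\circ$,
\begin{equation}\label{eq:cube}
P_J^\circ=p_*\omega_{X_J^\circ}\longrightarrow P_J=p_*\omega_{Z_J}=i^!p_*\omega_{X_J}.
\end{equation}

\emph{All terms are pure of weight zero.} The variety $X^\circ_J$ is smooth, being the flag variety for $\Gamma^\circ$, and it is projective over $M^\circ$. This handles $P^\circ_J$. For $P_J$, apply Lemma~\ref{lem:contr} to $p_*\omega_{X_J}$.

\emph{The morphism \eqref{eq:cube} is an isomorphism on total cofibres.} Let $C$ be the total cofibre of the direct images of the $\omega_{Z_J}$ on $Z$. The stalk of its Verdier dual at a point with underlying representation $V$ is a shift of the reduced cohomology of $\Delta(V)$. On $Z$ the new arrows vanish on the semisimplification of $V$. So at a point of $Z\smallsetminus X^\circ$ the representation $V$ is not semisimple. By Lemma~\ref{lem:building}, $C$ is supported on $X^\circ$. By base change, its $!$-restriction to $X^\circ$ is the total cofibre of the direct images of the $\omega_{X^\circ_J}$. This proves the claim.

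Regard \eqref{eq:cube} as a cube with one more direction. Its associated complex is the mapping cone of the chain map $P^\circ_\bullet\to P_\bullet$. By Lemma~\ref{lem:weight}, this chain map is a homotopy equivalence. It remains one after we apply the additive functor
\[ \Phi(F)=H^*(S,\iota^!\varphi_WF). \]
By Lemma~\ref{lem:contr} and properness of $p$, the group $\Phi(P_J)$ is $H_\cS(X_J,W)$, with the degrees on each component shifted by twice its dimension. The maps between these groups are the pushforwards. The same holds for $\Phi(P^\circ_J)$.

Finally, $X$ is open in a vector bundle over $\fM_d$, and its complement has codimension at least $N-|d|$ in every fibre. So in any fixed degree and for $N\gg0$, the groups $H_\cS(X_J,W)$ and $H_{\cS^\circ}(X^\circ_J,W)$ agree with those of the flag stacks, compatibly with pushforwards. The theorem follows.\qed

\section{A presentation of the Hall double}\label{sec:pres}
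In this section we prove Theorem~\ref{A}, together with an integral version. The base ring $\Bbbk$ is $K$ in general. If $\cH^+$ is even, we also allow $\Bbbk=R$. All algebras are taken over $\Bbbk$.

\begin{theorem}\label{thm:pres}
The algebra $\cD$ is the free product of $\cH^+$ and $\cH^-$ modulo the relations \eqref{eq:loc}. It suffices to impose them for $\alpha$ and $\beta$ in homogeneous generating sets. If $\cH^+$ is even, then so is $\cD$.
\end{theorem}

\begin{proof}
Twisting by a sign bicharacter is compatible with free products and presentations, so we undo the twist of \S\ref{ss:def} during the proof. Suppose first that $\Bbbk=K$.

Apply Theorem~\ref{thm:bar} to $\Gamma^+\sqcup\Gamma^-\subset\Gamma^\natural$. The CoHA of the subquiver is the super tensor product $H=\cH^+\otimes\cH^-$. Call $d=(n,n')$ \emph{mixed} if $n\neq0$ and $n'\ne0$. In mixed degrees $H$ is spanned by products, so $H_1(B(H))_d=0$.

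We claim that, for $d$ mixed, $H_2(B(H))_d$ is spanned by the cycles
\begin{equation}\label{eq:cycle}
\alpha\otimes\beta-(-1)^{|\alpha||\beta|}\beta\otimes\alpha,\qquad\alpha\in\cH^+_n,\ \beta\in\cH^-_{n'},
\end{equation}
where $\alpha$ and $\beta$ are generators. Modulo boundaries we have $xy\otimes z\equiv x\otimes yz$ for elements of nonzero dimension vector. Using this and the supercommutation of $\cH^+$ with $\cH^-$, we can move any element of $B_2(H)_d$ into
\[ (\cH^+_n\otimes\cH^-_{n'})\oplus(\cH^-_{n'}\otimes\cH^+_n). \]
Each summand maps isomorphically onto $H_d$, so the cycles here are spanned by the elements \eqref{eq:cycle}. If $\alpha=\alpha_1\alpha_2$, then, omitting Koszul signs,
\[ \alpha_1\alpha_2\otimes\beta\equiv\alpha_1\otimes\beta\alpha_2\equiv\beta\alpha_1\otimes\alpha_2\equiv\beta\otimes\alpha_1\alpha_2. \]
So \eqref{eq:cycle} is then a boundary. The same holds if $\beta$ is a product. This proves the claim.

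Next we compute the image of \eqref{eq:cycle} under $j_*$. The stack $\Fl_{(n,0),(0,n')}$ for $\Gamma^\natural$ is the total space of $\bigoplus_i\Hom(V_i^-,V_i^+)$ over the corresponding stack for the subquiver. The potential and the support condition are pulled back from the base, and $j$ is the zero section. Thus $j_*$ is multiplication by the Euler class $\rho_{n,n'}$. In the other order the bundle is dual, with Euler class $(-1)^{n\cdot n'}\rho_{n,n'}$. So the image of \eqref{eq:cycle} is the cycle
\begin{equation}\label{eq:image}
\sum\Bigl(\rho'\alpha\otimes\rho''\beta-(-1)^{n\cdot n'+|\alpha||\beta|}\rho''\beta\otimes\rho'\alpha\Bigr)\in B_2(\cD)_d.
\end{equation}
Its product in $\cD$ therefore vanishes. Once the twist is restored, this is the relation \eqref{eq:loc}.

Let $A$ be the algebra with the stated presentation. We have obtained a homomorphism $A\to\cD$, and it is bijective in degrees which are not mixed. Let $d$ be mixed, and suppose that it is bijective in all smaller degrees. Then multiplication in $A$ defines a surjection $B_2(\cD)_d\to A_d$, which kills the boundaries and the elements \eqref{eq:image}. By Theorem~\ref{thm:bar}, the map $B_2(\cD)_d\to\cD_d$ is surjective, and its kernel is spanned by exactly these elements. Hence $A_d\cong\cD_d$.

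Now suppose that $\cH^+$ is even. Then so is $\cH^-$, by Lemma~\ref{lem:op} and the isomorphism $\varphi_{-W}\cong\varphi_W$. The case just proved, for trivial $T$, shows that the non-equivariant double is generated by even classes. Thus $\cD$ is even. The maps \eqref{eq:kun} are then isomorphisms over $R$, and the argument above applies with $\Bbbk=R$.
\end{proof}

\section{An action on framed moduli spaces}\label{sec:action}
In this section we prove Theorem~\ref{B}. The pair $(\Gamma,W)$ is arbitrary, $\cS$ is the category of nilpotent representations, and all cohomology is $T$-equivariant. This section is not used in \S\ref{sec:Yangian}.

\subsection{Hecke operators}
Fix $r\in\N^I$, and let $P$ be the projective $\C\Gamma$-module with $r_i$ generators at the vertex $i$. The noncommutative Hilbert scheme $X(v)$ parametrizes submodules $L\subset P$ with $\dim P/L=v$. It is smooth of dimension $r\cdot v-\chi(v,v)$, and projective over $M_v$. Put
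\[ \mathcal V=\bigoplus_vH_{W^{-1}(0)}(X(v),W)\otimes_RK. \]

Let $\Hk(v,n)$ be the smooth variety of pairs $L'\subset L$ with $L\in X(v)$ and $L'\in X(v+n)$. Sending a pair to $L'$, to $L$ and to $L/L'$ gives maps
\[ p:\Hk\to X(v+n),\qquad q:\Hk\to X(v),\qquad k:\Hk\to[\Rep_n/G_n]. \]
The map $p$ is proper, of relative dimension $\chi(n,v)$. The map $k$ is smooth. So is $q$, because $L$ is projective; its relative dimension is $r\cdot n-\chi(n,n)-\chi(v,n)$. Since $\Hk$ is proper over $M_{v+n}$, it is proper over $X(v)\times M_n$. Hence $q$ is proper on the locus where $L/L'$ is nilpotent.

We have $p^*W=q^*W+k^*W$. So for $\alpha\in\cH^+$ and $\beta\in\cH^-$ we can define
\[ E_\alpha(x)=p_*(k^*\alpha\cdot q^*x),\qquad F_\beta(x)=q_*(k^*\theta(\beta)\cdot p^*x). \]
Base change on the variety of chains $L''\subset L'\subset L$, as in the proof of associativity of the CoHA, shows that $E$ is an action of $\cH^+$; compare \cite{So}. It also shows that $F$ is an action of the opposite of $\cH(\Gamma,-W,\cS)$, which is $\cH^-$ by Lemma~\ref{lem:op}.

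By Theorem~\ref{thm:pres}, Theorem~\ref{B} amounts to the following.

\begin{prop}\label{prop:local}
For $\alpha\in\cH^+_n$ and $\beta\in\cH^-_{n'}$ we have $\sum[E_{\rho'\alpha},F_{\rho''\beta}]=0$.
\end{prop}

\subsection{Proof of Proposition~\ref{prop:local}}
We use convolution in critical cohomology; compare \cite{VV}. Let $a:C\to Y$ and $b:C\to Y'$ be continuous maps from a locally compact semialgebraic set to smooth spaces with functions $f,f'$. Assume that $fa=f'b$, and that $b$ is proper over the given support. A Borel--Moore class on $C$ is a morphism $a^*\C\to b^!\omega_{Y'}$, up to shift. It defines an operator through
\[ a^*\varphi_f\C\to\varphi_{fa}a^*\C\to\varphi_{f'b}b^!\omega_{Y'}\to b^!\varphi_{f'}\omega_{Y'}. \]
A class pushed forward from a closed subset of $C$ defines the same operator as it does on that subset. Composition corresponds to the refined intersection product on the fibre product.

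We apply this with $Y$ the product of $X(v)$ and the two stacks carrying $\alpha$ and $\theta(\beta)$, and with $Y'=X(v+n-n')$. Up to the Koszul sign, $F_\beta E_\alpha$ and $E_\alpha F_\beta$ are given by
\[ C_1=\{L\supset L''\subset L'\},\qquad C_2=\{L\subset L'''\supset L'\}, \]
with their refined intersection classes $[C_1]$ and $[C_2]$. The classes $\alpha$ and $\theta(\beta)$ are evaluated on representations $V^+$ and $V^-$ of dimensions $n$ and $n'$. These are $L/L''$ and $L'/L''$ on $C_1$, and $L'''/L'$ and $L'''/L$ on $C_2$.

The open subschemes $\{L\cap L'=L''\}\subset C_1$ and $\{L+L'=L'''\}\subset C_2$ are isomorphic, compatibly with $V^\pm$. Call them $U$. The variety $C_2$ is smooth because $q$ is smooth. With $u=v-n'$, the relative dimensions above show that both fibre products have expected dimension
\[ r\cdot(v+n)-\chi(u,u)-\chi(n,n)-\chi(n',n')-\chi(u,n+n'). \]
Thus $U$ is smooth of the expected dimension, and both $[C_1]$ and $[C_2]$ restrict to $[U]$.

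Up to sign, $\rho_{n,n'}$ is the Euler class of $\mathcal E=\bigoplus_i\Hom(V^+_i,V^-_i)$. We construct continuous sections of $\mathcal E$ which vanish only inside $U$.

Let $P_0\subset P$ be spanned by the paths of length at most $|v|+|n|$. It surjects onto all the quotients of $P$ which occur, so we may replace every submodule by its intersection with $P_0$. Give $P_0$ the Hermitian metric in which the paths are orthonormal. It is invariant under the maximal compact subgroup of $T$, which suffices for equivariant cohomology. Write $\ominus$ for orthogonal complement.

On $C_1$, identify $V^+$ with $A=L\ominus L''$ and $V^-$ with $B=L'\ominus L''$. Let $s_1:A\to B$ be the orthogonal projection. If $s_1=0$, then $A\cap B=0$, so the point lies in $U$.

On $C_2$, let $s_2:L'''\ominus L'\to L'''\ominus L$ be the orthogonal projection. If $s_2=0$, then $L'''\ominus L'\subset L$, so the point again lies in $U$.

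On $U$ we have $L'''\ominus L''=A\oplus B$. Inside this space $s_2$ is the projection $B^\perp\to A^\perp$. The two descriptions of $V^+$ and $V^-$ are identified by the projections $A\to B^\perp$ and $B\to A^\perp$. For $x\in A$,
\[ \mathrm{pr}_{A^\perp}\mathrm{pr}_{B^\perp}x=\mathrm{pr}_{A^\perp}(x-\mathrm{pr}_Bx)=-\mathrm{pr}_{A^\perp}\mathrm{pr}_Bx. \]
Hence $s_2=-s_1$ on $U$.

The two sections therefore have the same zero locus $O\subset U$, and it is closed in both $C_1$ and $C_2$. A localized Euler class depends only on a neighbourhood of the zero locus. It is unchanged when a section of a complex bundle is multiplied by $-1$. So $e(\mathcal E)\cap[C_1]$ and $e(\mathcal E)\cap[C_2]$ are pushforwards of one Borel--Moore class on $O$, and they define the same operator.\qed

\section{Yangian as a reduced Hall algebra}\label{sec:Yangian}
In this section we specialize to tripled quivers and prove Theorem~\ref{C}.

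\subsection{The preprojective CoHA}
Let $Q$ be any finite quiver, with $a_{ij}$ arrows from $i$ to $j$. Its triple $\Gamma$ has the arrows $h$ of $Q$, their reverses $h^*$, and a loop $\omega_i$ at each vertex. The potential is $W=(\sum_i\omega_i)\sum_h[h,h^*]$. Put
\[ c_{ij}=2\delta_{ij}-a_{ij}-a_{ji},\qquad n_{ij}=\delta_{ij}+a_{ij}+a_{ji}. \]
Take $T$ with $R=\C[\hbar,t_h:h\in Q]$, where $t_{h^*}=\hbar-t_h$ and $t_{\omega_i}=-\hbar$. Let $\cS$ consist of the representations whose composition factors are killed by all $h$ and $h^*$. Let $\Bbbk=R$ if $Q$ has no edge-loops, and $\Bbbk=K$ otherwise.

As usual, a further sign is needed to match the Yangian. Put $\epsilon(d,d')=(-1)^{\sum a_{ij}d_id'_j}$, and multiply the product of $\cD$ by $\epsilon(d_1^+,d_2^+)\epsilon(d_2^-,d_1^-)$. This does not affect \eqref{eq:loc}.

The rank one part of $\cH^+$ at $i$ is free over $\Bbbk[z]$, generated by the fundamental class $e_{i,0}$ of the support. Put $e_{i,r}=z^re_{i,0}$. The substitution $\omega_i\mapsto-\omega_i$ changes the sign of $W$, so Lemma~\ref{lem:op} identifies $\cH^-$ with $(\cH^+)^{\mathrm{op}}$. Let $f_{i,r}=w^rf_{i,0}$ correspond to $e_{i,r}$.

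We use the following known results.

\begin{prop}[\cite{SV1,JN}]\label{prop:known}
The $\Bbbk$-algebra $\cH^+$ is generated by the $e_{i,r}$. The assignment $e_{i,r}\mapsto z_i^r$ embeds it in the shuffle algebra with kernel
\[ \zeta_{ij}(z,w)=(-1)^{a_{ij}}(w-z)^{-\delta_{ij}}\prod_{h:i\to j\text{ in }\Gamma}(w-z+t_h). \]
If $Q$ has no edge-loops, then $\cH^+$ is even.
\end{prop}

If $Q$ has no edge-loops, dimensional reduction \cite{Da,RS,YZ3} identifies $\cH^+$ with the CoHA of Lusztig's nilpotent stack. The assertions are then \cite[Theorem~A and Remark~5.10]{SV1}. For general $Q$ they are stated in \cite[\S1.2]{JN} for the support condition that the $\omega_i$ be nilpotent. The two support conditions give the same algebra over $K$, by the localization theorem, because the origin is the only $T$-fixed point in the image of the critical locus in $M_d$.

\subsection{The Yangian}
Define monic polynomials of degree $n_{ij}$, with products over arrows of $\Gamma$, by
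\[ p_{ij}(u)=\prod_{h:j\to i}(u+t_h),\qquad q_{ij}(u)=\prod_{h:i\to j}(u-t_h). \]
They agree modulo $\hbar$. So we can write
\[ g_{ij}=q_{ij}/p_{ij}=1+\hbar\gamma_{ij},\qquad\gamma_{ij}(u)=c_{ij}u^{-1}+\dots\in R[\![u^{-1}]\!]. \]

We use the following notation for a family of elements $x_r$, $r\ge0$. An identity containing the symbol $x(z)$ stands for all the identities obtained by multiplying it by a polynomial and then replacing $z^rx(z)$ by $x_r$. For example, since $\zeta_{ij}(z,w)/\zeta_{ji}(w,z)=g_{ij}(z-w)$, Proposition~\ref{prop:known} gives
\begin{equation}\label{eq:ee}
p_{ij}(z-w)\,e_i(z)e_j(w)=q_{ij}(z-w)\,e_j(w)e_i(z).
\end{equation}

Fix $m\in\N^I$. Put $\eta_i=1$ if $m_i=0$, and $\eta_i=0$ otherwise. Define an affine transformation of series in $u^{-1}$ by
\[ A_{ij}^w(x)=g_{ij}(u-w)\,x+\eta_i\gamma_{ij}(u-w). \]
Here $g_{ij}$ and $\gamma_{ij}$ are expanded in $u^{-1}$, with coefficients polynomial in $w$. For fixed $i$ these transformations are invertible and commute with one another. Indeed, a composite of two of them has the symmetric form $gg'x+\eta_i(\gamma+\gamma'+\hbar\gamma\gamma')$.

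\begin{definition}\label{def:Y}
The shifted Yangian $Y_{-m}(Q)$ is generated by the algebras $\cH^\pm$ and by pairwise commuting elements $\xi_{i,r}$, for $i\in I$ and $r\ge0$. With $\Xi_i(u)=\sum_r\xi_{i,r}u^{-r-1}$, the relations are
\begin{align}
&\xi_{i,r}=\delta_{r,m_i-1}\quad\text{for }r<m_i,\tag{Y0}\\
&[e_{i,r},f_{j,s}]=\delta_{ij}\xi_{i,r+s},\tag{Y1}\\
&\Xi_i(u)e_j(w)=e_j(w)A^w_{ij}(\Xi_i(u)),\tag{Y2}\\
&f_j(w)\Xi_i(u)=A^w_{ij}(\Xi_i(u))f_j(w).\tag{Y3}
\end{align}
The Yangian of $Q$ is $Y_0(Q)$.
\end{definition}

For $m_i=0$, relation (Y2) is the familiar one: the current $1+\hbar\Xi_i(u)$ conjugates $e_j(w)$ by $g_{ij}(u-w)$. The Serre relations and their higher analogues are contained in $\cH^\pm$. We include the standard proof that these algebras do not collapse.

\begin{prop}\label{prop:tri}
Let $Y^0=\Bbbk[\xi_{i,r}:r\ge m_i]$. Multiplication is an isomorphism $\cH^+\otimes Y^0\otimes\cH^-\to Y_{-m}(Q)$.
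\end{prop}
\begin{proof}
First replace $\cH^\pm$ by the free algebras $F^\pm$ on the $e_{i,r}$ and the $f_{i,r}$. The relations are then rules for rewriting words in the order $e,\xi,f$. The overlaps $\xi\xi e$ and $f\xi\xi$ are resolved because the $\xi$ commute. The overlap $f\xi e$ is resolved because the $A_{ij}^w$ commute and the right side of (Y1) depends only on $r+s$. By the diamond lemma, the resulting algebra is $F^+\otimes Y^0\otimes F^-$.

Let $J^\pm$ be the kernel of $F^\pm\to\cH^\pm$. It is stable under multiplication by colour-symmetric polynomials, so (Y2) gives $Y^0J^+\subset J^+Y^0$. Let $x\in F^+$ have shuffle image $x(z)$, and use (Y1) and (Y2) to move the Cartan factors in $[x,f_{j,s}]$ to the right. The image of $\hbar[x,f_{j,s}]$ in $\cH^+\otimes Y^0$ is then
\[ \Res_u\frac{u^s\,x(z_1,\dots,z_{k-1},u)}{\prod_{b<k}\zeta_{i_bj}(z_b,u)}\,\bigl(\eta_j+\hbar\Xi_j(u)\bigr). \]
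Here one variable of colour $j$ is set equal to $u$, the others have colours $i_b$, and $\Res_u$ is the coefficient of $u^{-1}$ in the expansion at infinity. This expression vanishes for $x\in J^+$. Since $\cH^+$ is $\Bbbk$-free, we get $[J^+,f_{j,s}]\subset J^+Y^0$.

Hence $J^+Y^0F^-$ is a two-sided ideal. By symmetry, so is $F^+Y^0J^-$. Dividing by their sum proves the proposition.
\end{proof}

\subsection{Relation with the Hall double}
By Theorem~\ref{thm:pres} and Proposition~\ref{prop:known}, the algebra $\cD$ is the free product of $\cH^+$ and $\cH^-$ modulo
\begin{equation}\label{eq:ef}
(z-w)^{\delta_{ij}}[e_i(z),f_j(w)]=0.
\end{equation}
Put $\xi_{i,r}=[e_{i,r},f_{i,0}]\in\cD$. With this definition, \eqref{eq:ef} is equivalent to (Y1).

Define the \emph{reduced Hall double} $\overline\cD_m$ to be the quotient of $\cD$ by (Y0) and by the coefficients of $u^{-r-1}$ in (Y2) and (Y3) for $m_i\le r<n_{ij}$.

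\begin{theorem}\label{thm:main}
For every quiver $Q$ and every $m\in\N^I$, the identity maps of $\cH^\pm$ extend to an isomorphism $\overline\cD_m\cong Y_{-m}(Q)$.
\end{theorem}
\begin{proof}
All the defining relations of $\overline\cD_m$ hold in $Y_{-m}(Q)$. So we must show that (Y2), (Y3) and the commutativity of the $\xi_{i,r}$ hold in $\overline\cD_m$. The presentation \eqref{eq:ef} has an anti-involution $e_{i,r}\leftrightarrow f_{i,r}$. It fixes the $\xi_{i,r}$ and exchanges (Y2) with (Y3), so (Y3) will follow from (Y2).

\emph{Step 1.} We claim that in $\cD$
\begin{equation}\label{eq:xe}
p_{ij}(z-w)\,\xi_i(z)e_j(w)-q_{ij}(z-w)\,e_j(w)\xi_i(z)=0.
\end{equation}
For $i\ne j$, take the commutator of \eqref{eq:ee} with $f_{i,0}$.

For $i=j$, let $\Lambda(P)\in\cD$ be the left side of \eqref{eq:xe} multiplied by a polynomial $P(z,w)$. Multiply \eqref{eq:ee} by $P$ and take the commutator with $f_{i,s}$. Since $n_{ii}$ is odd, we have $p_{ii}(-u)=-q_{ii}(u)$, and the result is
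\[ \Lambda\bigl(z^sP(z,w)\bigr)+\Lambda\bigl(z^sP(w,z)\bigr)=0. \]
Thus $\Lambda$ kills $z^s$ times any symmetric polynomial. Such products span $\Bbbk[z,w]$, so $\Lambda=0$.

\emph{Step 2.} For $P\in\Bbbk[u,w]$, put
\[ \Theta(P)=\Res_uP(u,w)\bigl(\Xi_i(u)e_j(w)-e_j(w)A^w_{ij}(\Xi_i(u))\bigr). \]
Relation (Y2) says that $\Theta=0$. The function $p_{ij}\gamma_{ij}$ is a polynomial, so it contributes no residue. Hence \eqref{eq:xe} shows that $\Theta$ vanishes on multiples of $p_{ij}(u-w)$. This polynomial is monic in $u$, so it remains to treat $P=u^rw^s$ with $r<n_{ij}$.

If $r\ge m_i$, then $\Theta(P)=0$ by the definition of $\overline\cD_m$. If $r<m_i$, then $\eta_i=0$ and
\[ \Theta(P)=[\xi_{i,r},e_{j,s}]-\hbar\Res_uu^rw^s\gamma_{ij}(u-w)e_j(w)\Xi_i(u). \]
By (Y0), the element $\xi_{i,r}$ is a scalar and $\Xi_i(u)=O(u^{-m_i})$. As $\gamma_{ij}=O(u^{-1})$, both terms vanish. This proves (Y2).

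\emph{Step 3.} By (Y2) and (Y3), moving $\Xi_i(u)$ to the right past $e_j(w)$ applies $A_{ij}^w$, and moving it past $f_j(w')$ applies $(A_{ij}^{w'})^{-1}$. These transformations commute. Therefore
\[ \Xi_i(u)\,[e_j(w),f_j(w')]=[e_j(w),f_j(w')]\,A^w_{ij}(A^{w'}_{ij})^{-1}(\Xi_i(u)). \]
The last factor is congruent to $\Xi_i(u)$ modulo $w-w'$, and $w-w'$ kills the commutator by \eqref{eq:ef}. Hence $\Xi_i(u)$ commutes with every $\xi_{j,s}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{C}]
If $m_i\ge n_{ij}$ for all $i,j$, then only (Y0) is imposed in $\overline\cD_m$. This is part (2).

In part (1) we have $m=0$ and $n_{ij}\le1$. So only the coefficients of $u^{-1}$ in (Y2) and (Y3) are imposed, and these are the stated relations. For $n_{ij}=0$ they hold already in $\cD$, by \eqref{eq:xe}.

Finally, let $Q$ be of finite type. Since $\cD$ is even, setting $t_h=\hbar/2$ gives the Hall double for the corresponding one-dimensional torus. As $Q$ is a tree, the parameters $t_h-\hbar/2$ can be absorbed by translating the Chern roots. So $\cH^+$ specializes to the spherical shuffle algebra, which is $Y_\hbar^+(\fg_Q)$ by \cite[Theorem~D]{YZ1}. Moreover $g_{ij}(u)$ becomes $(u+\hbar c_{ij}/2)/(u-\hbar c_{ij}/2)$. Definition~\ref{def:Y} is then Drinfeld's presentation of $Y_\hbar(\fg_Q)$.
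\end{proof}

\begin{remark}\label{rmk:nogo}
Let $Q$ have no edge-loops. The Yangian itself cannot be a CoHA in which the $e_{i,r}$ and the $f_{i,r}$ are the rank one classes at two disjoint sets of vertices. In such a CoHA, the first Chern class of the tautological bundle on the first set acts as a derivation, with $e_{i,r}\mapsto e_{i,r+1}$ and $f_{i,r}\mapsto0$. Applying it to $[\xi_{i,0},e_{i,s}]=2e_{i,s}$ gives $[\xi_{i,1},e_{i,s}]=0$. This contradicts (Y2) and Proposition~\ref{prop:tri}.
\end{remark}

\end{document}
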